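\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Lp}[1]{\|#1\|_{L_p}}

\begin{document}
\title{Two-sided bounds for sample covariance matrices\\ of arbitrary random vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_N$ be independent random vectors in $\R^n$, with arbitrary distributions, and let $M=\sum_i X_iX_i^T$. For every $p\ge 2\vee\log n$ we determine, up to absolute constants, the $L_p$ norm of the operator norm of $M$ and of its symmetrization. The answer involves only the lengths of the vectors, the matrix variance, and scalar quadratic forms in a fixed direction. For isotropic vectors of length $O(\sqrt n)$ this gives a formula for the number of samples that the sample covariance matrix needs, and so identifies the distributions for which the logarithm in Rudelson's inequality is necessary. We also remove the logarithmic factor from Tikhomirov's bound for heavy-tailed distributions, and turn the sparse Hanson--Wright inequalities into operator norm bounds for both sparsified and partially observed subgaussian vectors. The main tool is a deterministic leave-one-out inequality for Gram matrices.
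\end{abstract}

{\bf Keywords:} Sample covariance matrix; Rudelson's inequality; Sparse quadratic forms; Weak and strong moments.

AMS Subject Classification: 60B20, 60E15.

\section{Introduction}
This paper is about the operator norm of
$$M=\sum_{i=1}^N X_iX_i^T,$$
where $X_1,\dots,X_N\in\R^n$ are independent. Sample covariance matrices have this form. So does the matrix $D_0D_\xi D_0=\sum_i\xi_id_id_i^T$, obtained by sampling the columns $d_i$ of a symmetric matrix $D_0$ with Bernoulli variables $\xi_i$, which underlies the sparse Hanson--Wright inequalities of Zhou \cite{Zhou}.

Those inequalities, and their refinements such as \cite{HWZ}, control one quadratic form at a time. Covariance estimation, which motivated them, requires control of $v^TMv$ in all directions $v$ at once. A net argument needs scalar bounds that fail with probability $e^{-cn}$, and for sparse or heavy-tailed vectors these are too weak. Rudelson's inequality \cite{Rud} applies to every distribution, but costs a factor $\sqrt{\log n}$ that is sometimes necessary and often not. We show that scalar bounds with failure probability about $1/n$ always suffice, and that they give the right answer.

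We write $|x|$ for the Euclidean norm, and $\|A\|$, $\|A\|_F$ for the operator and Frobenius norms. The effective rank of $A\succeq0$ is $r(A)=\tr A/\|A\|$. For a random matrix or scalar $Y$ we put $\Lp Y=(\E\|Y\|^p)^{1/p}$. The letters $C,c$ stand for positive absolute constants, not always the same, and $a\asymp b$ means $cb\le a\le Cb$. Let $\ve_1,\dots,\ve_N$ be independent random signs, independent of the $X_i$, and let $Z=\sum_i\ve_iX_iX_i^T$. By symmetrization \cite[Lemma 6.3]{LT},
\begin{equation}\label{sym}
\Lp{M-\E M}\le 2\Lp Z\le 4\Lp{M-\E M}+2\Big\|\sum_i\ve_i\,\E X_iX_i^T\Big\|_{L_p}.
\end{equation}
The parameters of the problem are
$$\sigma^2=\Big\|\sum_i\E|X_i|^2X_iX_i^T\Big\|,\qquad
U_p=\big\|\max_i|X_i|^2\big\|_{L_p},\qquad
W_p=\sup_{|v|=1}\Big\|\sum_i\ve_i\ip{X_i,v}^2\Big\|_{L_p},$$
and $\tau=\sum_i\E|X_i|^4$, which satisfies $\tau\le n\sigma^2$. In $W_p$ the supremum is outside the expectation. Thus $W_p$ concerns only sums of independent real variables, whose moments are known up to constants \cite{Lat}.

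Our main result is the following.

\begin{theorem}\label{thm:main}
Let $p\ge2$, and let $X_1,\dots,X_N\in\R^n$ be independent with $U_p<\infty$. Suppose $\tau\le e^p\sigma^2$, which holds whenever $p\ge\log n$. Then
$$\Lp Z\asymp\sigma+U_p+W_p .$$
In particular $\Lp{M-\E M}\le C(\sigma+U_p+W_p)$.
\end{theorem}

No factor depending on $p$ or $n$ multiplies $\sigma$ or $U_p$. The next theorem dispenses with $\sigma$. Its second part determines the norm of any random matrix with independent rows.

\begin{theorem}\label{thm:rows}
Let $p\ge2$, and let $X_1,\dots,X_N\in\R^n$ be independent with $U_p<\infty$. If $\|\E M\|\le\nu$ and $\tr\E M\le e^p\nu$, then
\begin{equation}\label{rud}
\Lp{M-\E M}\le C\big(\sqrt{\nu U_p}+U_p+W_p\big).
\end{equation}
If $p\ge\log r(\E M)$, then
\begin{equation}\label{rows}
\Lp M\asymp\big\|\max_i|X_i|^2\big\|_{L_p}+\sup_{|v|=1}\Lp{v^TMv}.
\end{equation}
\end{theorem}

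The method also gives the sharp form of the noncommutative Khintchine inequality for rank-one coefficients, which need not be symmetric.

\begin{theorem}\label{thm:gauss}
Let $G=\sum_ig_ia_ib_i^T$, where $a_i,b_i\in\R^n$ are fixed and the $g_i$ are independent standard Gaussian variables. Put
$$\sigma_G^2=\|\E GG^T\|\vee\|\E G^TG\|,\qquad\sigma_*^2=\sup_{|u|=|v|=1}\sum_i\ip{a_i,u}^2\ip{b_i,v}^2.$$
For every even integer $k\ge2$,
$$\|G\|_{L_k}\le n^{1/k}\sqrt{8(\sigma_G^2+k\sigma_*^2)}.$$
Hence $\E\|G\|\le C(\sigma_G+\sigma_*\sqrt{\log n})$.
\end{theorem}

All three results rest on a deterministic statement. It bounds a Gram matrix by a diagonal matrix whose $i$th entry is a quadratic form in the $i$th vector, with coefficients that depend only on the \emph{other} vectors.

\begin{theorem}\label{thm:loo}
To every finite family $(a_i)_{i\in S}$ in $\R^n$ one can assign a matrix $R_S\succeq0$ with $\tr R_S\le|S|$, as a Borel function of the family, so that for every family and all real $c_i$,
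$$\Big|\sum_{i\in S}c_ia_i\Big|^2\le2\sum_{i\in S}c_i^2\big(|a_i|^2+a_i^TR_{S\setminus i}\,a_i\big).$$
\end{theorem}

We also need two elementary lemmas. For $z\in[0,\infty)^N$ and an integer $k\ge1$, let
$$\|z\|_{(k)}=\sup\Big\{\sum_ih_iz_i:\ \max_i|h_i|\le1,\ \sum_ih_i^2\le k\Big\}.$$
This is at least the sum of any $k$ coordinates of $z$.

\begin{lemma}\label{lem:K}
If $2\le p\le k\le2p$, then $\|z\|_{(k)}\le C\Lp{\sum_i\ve_iz_i}$. Moreover, for every $t>0$,
$$\sum_iz_i\min(t,kz_i)\le\big(t+\|z\|_{(k)}\big)\|z\|_{(k)}.$$
\end{lemma}

\begin{lemma}\label{lem:trunc}
Let $q\ge1$, $0<U_q<\infty$ and $L\ge eU_q$. Put $X_i'=X_i1_{\{|X_i|^2\le L\}}$ and $Z'=\sum_i\ve_iX_i'X_i'^T$. Then $\|Z-Z'\|_{L_q}\le2e^2U_q$.
\end{lemma}

Primed parameters will refer to the truncated vectors $X'_i$. Clearly $\sigma'\le\sigma$ and $\tau'\le\tau$, and $W'_p\le W_p$ by the contraction principle.

Section~\ref{sec:cons} compares the theorems with earlier work and derives their consequences. Sections \ref{sec:main}, \ref{sec:rows}, \ref{sec:gauss} and \ref{sec:loo} contain the proofs of the four theorems, in the order stated. The two lemmas are proved in the appendices.

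\section{Consequences and related work}\label{sec:cons}
For general distributions, the inequalities of Rudelson \cite{Rud} and Tropp \cite{Tro} place the norm of $Z$ between $\sigma+U_2$ and $\sigma\sqrt{\log n}+U_2\log n$, up to constants. The logarithms have been removed for successively larger classes of distributions. These include log-concave laws \cite{ALPT} and laws whose marginals have enough moments \cite{Ver,SV,MP,GLPT}. The latter line led to the following theorem.

\begin{theorem}[Tikhomirov \cite{Tik}]\label{thm:tik}
Let $X$ be centered and isotropic, with $\sup_{|v|=1}\|\ip{X,v}\|_{L_q}\le\kappa$ for some $2<q\le4$. Let $\widehat\Sigma$ be the sample covariance matrix of $N\ge2n$ independent copies of $X$. With probability at least $1-1/n$,
$$\|\widehat\Sigma-I\|\le C(q)\Big(\frac1N\max_i|X_i|^2+\kappa^2\Big(\frac nN\Big)^{1-2/q}\log^4\frac Nn\Big).$$
\end{theorem}

For $q>4$ he obtains the rate $\sqrt{n/N}$ without the logarithm, and dimension-free versions appear in \cite{AZ,JMSW}. Two-sided bounds are known for Gaussian vectors \cite{KL}, and for several classes of matrices with independent \emph{entries} \cite{Seg,BH,LHY}. The shape of Theorem~\ref{thm:main}, with a weak moment of order $\log n$, follows a conjecture of Lata{\l}a and \'Swi\k{a}tkowski \cite{LS} on Rademacher entries. Intrinsic freeness \cite{BBH,BrH} gives sharp leading constants for general independent sums when certain further parameters are small compared with powers of $\log n$. To our knowledge, no two-sided bound for arbitrary independent vectors was available.

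When the $a_i,b_i$ are multiples of coordinate vectors, Theorem~\ref{thm:gauss} is the bound of Bandeira and van Handel \cite{BH}, up to constants. For coefficient matrices of unrestricted rank that bound is false \cite[Section 8.1]{BBH}.

Our proofs borrow several ideas. Splitting a multiplication operator into raising and lowering parts is the standard Fock space computation. The reduction to small subsets of the sample goes back to Bourgain \cite{Bou} and is central in \cite{ALPT,GLPT,Tik}. Diagonal majorants of Gram matrices arise from a log-likelihood in the work of Anari, Gurvits, Oveis Gharan and Saberi on permanents \cite{AGOS}. The log-determinant term that makes our majorant stable is the one used in hedged maximum likelihood \cite{BK}. Finally, we use the solution of the Kadison--Singer problem \cite{MSS} as a decoupling device.

For the rest of this section, the $X_i$ are independent copies of a vector $X$. We write
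$$\Sigma=\E XX^T,\qquad\widehat\Sigma=M/N,\qquad\kappa_s=\sup_{|v|=1}\|\ip{X,v}^2\|_{L_s}.$$
By \cite[Corollary 2]{Lat}, for $p\ge2$,
\begin{equation}\label{lat}
W_p\asymp\sup\Big\{\frac ps\Big(\frac Np\Big)^{1/s}\kappa_s:\ 2\vee\frac pN\le s\le p\Big\}.
\end{equation}

\begin{corollary}\label{cor:iid}
If $2\vee\log n\le p\le N$ and $U_p<\infty$, then
$$\Lp{\widehat\Sigma-\Sigma}+\|\Sigma\|\sqrt{\frac pN}\ \asymp\ \sqrt{\frac{\|\E|X|^2XX^T\|}N}+\frac{U_p}N+\sup_{2\le s\le p}\frac{\kappa_s}s\Big(\frac pN\Big)^{1-1/s}.$$
If $\Sigma=I$ and $p\le n$, the second term on the left may be omitted.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main} and \eqref{lat}, the right side is comparable to $\Lp Z/N$. Now use \eqref{sym}, the bound $\Lp{\sum_i\ve_i}\le\sqrt{pN}$, and $\kappa_2\ge\|\Sigma\|$. If $\Sigma=I$, then
$$\E\|\widehat\Sigma-I\|^2\ge\frac1n\E\|\widehat\Sigma-I\|_F^2=\frac{\E|X|^4-n}{nN}\ge\frac{n-1}N,$$
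which is at least $p/(2N)$ when $2\le p\le n$.
\end{proof}

Vershynin \cite{Ver} asked for which distributions $O(n)$ samples suffice. With the error measured in $L_{\log n}$, the next corollary gives the sample size for every isotropic law of radius $O(\sqrt n)$.

\begin{corollary}\label{cor:size}
Let $n\ge2$, $\Sigma=I$ and $|X|^2\le Kn$ almost surely. For $p=2\vee\log n$ and $0<\epsilon\le1$, put
$$N_*=\max\Big\{\frac n{\epsilon^2},\ \ p\sup_{2\le s\le p}\Big(\frac{\kappa_s}{s\epsilon}\Big)^{s/(s-1)}\Big\}.$$
Then $\Lp{\widehat\Sigma-I}\le CK\epsilon$ if $N\ge N_*$, and $\Lp{\widehat\Sigma-I}\ge c\epsilon$ if $p\le N\le N_*$.
\end{corollary}
\begin{proof}
Here $n\le\|\E|X|^2XX^T\|\le Kn$ and $U_p\le Kn$. Also, $\kappa_ss^{-1}(p/N)^{1-1/s}\le\epsilon$ if and only if $N\ge p(\kappa_s/(s\epsilon))^{s/(s-1)}$. Apply Corollary~\ref{cor:iid}.
\end{proof}

For example, if $X$ is uniform on $\{\sqrt n\,e_j\}$, then $\kappa_s=n^{1-1/s}$ and $N_*\asymp\epsilon^{-2}n\log n$.

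Next we remove the logarithm from Theorem~\ref{thm:tik} in expectation, including at the endpoint $q=4$, and replace $n$ by the effective rank.

\begin{corollary}\label{cor:heavy}
Let $2<q\le4$, and suppose $\|\ip{X,v}\|_{L_q}\le\kappa\|\ip{X,v}\|_{L_2}$ for all $v$. Then
$$\E\|\widehat\Sigma-\Sigma\|\le\frac C{q-2}\Big(\frac1N\E\max_i|X_i|^2+\kappa^2\|\Sigma\|\Big(\frac{r(\Sigma)}N\Big)^{1-2/q}\Big).$$
\end{corollary}
\begin{proof}
Normalize $\|\Sigma\|=1$, and put $r=r(\Sigma)$, $u=q/2$ and $p=2+\log r$. Minkowski's inequality gives $\E|X|^{2u}\le(\kappa^2r)^u$. Truncate at
$$L=eU_1+\kappa^2N^{1/u}r^{1-1/u},\qquad\text{so that}\qquad N\kappa^{2u}r^{u-1}\le L^u.$$
By H\"older's inequality,
$$\sigma'^2\le NL^{2-u}\sup_{|v|=1}\E|X|^{2(u-1)}\ip{X,v}^2\le L^2,\qquad\tau'\le NL^{2-u}\E|X|^{2u}\le rL^2 .$$
For $s\ge2$ and $|v|=1$ we have $N\E\ip{X',v}^{2s}\le NL^{s-u}\kappa^{2u}\le L^sr^{1-u}$. So \eqref{lat} gives
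$$W_p'\le CL\sup_{s\ge2}\frac ps\,e^{-(u-1)p/s}\le\frac{CL}{u-1}.$$
Proposition~\ref{prop:bdd} below yields $\Lp{Z'}\le CL/(u-1)$. Lemma~\ref{lem:trunc} gives $\E\|Z-Z'\|\le2e^2U_1$. Finally, $\E\|M-\E M\|\le2\E\|Z\|$.
\end{proof}

\begin{remark}
The lower bound on $p$ cannot be dropped. If $X$ is uniform on $\{e_j\}$ and $N=n$, the right side of \eqref{rows} is bounded for $p=2$, whereas $\E\|M\|\to\infty$. For smaller $p$ our results give upper bounds only, by monotonicity. For $M-\E M$, as opposed to $Z$ and $M$, the matching lower bound holds up to the last term of \eqref{sym}.
\end{remark}

\subsection{Implications for sparse subgaussian vectors}
Let $D_0=[d_1,\dots,d_n]$ be symmetric and $A_0=D_0^2$. In \cite{Zhou}, the norm of $D_0D_\xi D_0$ is bounded by $\|A_0\|$. Formula \eqref{rows} gives its true order: for any independent Bernoulli variables $\xi_i$ and $p\ge2\vee\log n$,
$$\Lp{D_0D_\xi D_0}\asymp\big\|\max_i\xi_i|d_i|^2\big\|_{L_p}+\sup_{|v|=1}\Big\|\sum_i\xi_i\ip{d_i,v}^2\Big\|_{L_p}.$$

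We now obtain matrix versions of the two inequalities of \cite{Zhou}. Let $\gamma\in\R^n$ have independent centered coordinates with variance one and $\psi_2$ norm at most $K$. Let $\xi$ be independent of $\gamma$, with independent Bernoulli($\delta$) coordinates. The symbol $\circ$ denotes the entrywise product.

\begin{corollary}\label{cor:sparse}
Let $X$ be either $D_0(\gamma\circ\xi)$ or $(D_0\gamma)\circ\xi$. Put $r=r(A_0)$, and let $p\ge2\vee\log(rN)$. Then
$$\frac1\delta\Lp{\widehat\Sigma-\Sigma}\le CK^2\|A_0\|(\epsilon+\epsilon^2),\qquad\text{where }\ \epsilon^2=\frac rN+\frac p{\delta N}.$$
\end{corollary}
\begin{proof}
Normalize $\|A_0\|=1$, and note that $K\ge c$. In both cases $\tr\Sigma=\delta r$ and $\|\Sigma\|\le\delta$. Since $\|A_0\|_F^2\le r$, Theorems 1.1 and 1.2 of \cite{Zhou} give, in the first and second case respectively,
$$\PP\big(\big||X|^2-\delta r\big|>t\big)\le2\exp\Big(-c\min\Big(\frac{t^2}{K^4\delta r},\frac t{K^2}\Big)\Big).$$
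Hence $U_p\le N^{1/p}\Lp{|X|^2}\le CK^2(\delta r+p)$.

Let $|v|=1$. Given $\xi$, the variable $\ip{X,v}$ has $\psi_2$ norm at most $CK\sqrt\beta$. Here $\beta=|\xi\circ D_0v|^2$ in the first case and $\beta=|\xi\circ v|^2$ in the second. As $\beta\le1$ and $\E\beta\le\delta$, we get $\kappa_s\le CK^2s\delta^{1/s}$. Then \eqref{lat} gives $W_p\le CK^2(\sqrt{pN\delta}+p)$. Apply \eqref{rud} with $\nu=N\delta$.
\end{proof}

The second case models missing data. The usual unbiased estimator $\widehat A$ of $A_0$ divides the diagonal of $\widehat\Sigma$ by $\delta$ and the other entries by $\delta^2$, so $\|\widehat A-A_0\|\le3\delta^{-2}\|\widehat\Sigma-\Sigma\|$. If $N\ge r$ and $\delta r\ge2\vee\log(rN)$, we conclude that
$$\E\|\widehat A-A_0\|\le CK^2\|A_0\|\sqrt{\frac r{\delta^2N}}.$$
Lounici \cite{Lou} proved this rate with an extra factor $\sqrt{\log n}$. Abdalla \cite{Abd} attained it without the logarithm using a different estimator.

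In the first case, take $D_0$ to be an orthogonal projection of rank $r\ge2$. The corollary then says that a sparse sign matrix with independent entries, $O(r)$ rows, and on average $O(\log r)$ nonzero entries per column embeds an $r$-dimensional subspace with constant distortion. This is the scaling conjectured in \cite{NN}. That problem is under active study (see \cite{Tik2}), and we mention it only as an illustration.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
The lower bound is immediate. Indeed, $\sigma^2=\|\E Z^2\|\le\E\|Z\|^2$ and $W_p\le\Lp Z$. Also $U_p\le2\Lp Z$, by L\'evy's inequality $\PP(\max_i|X_i|^2>t)\le2\PP(\|Z\|>t)$ \cite[Proposition 2.3]{LT}.

For the upper bound we may assume $U_p>0$. Truncate at $L=eU_p$ by Lemma~\ref{lem:trunc}, and apply the next proposition to the $X_i'$ with $\Lambda=\sigma+L+W_p$.

\begin{proposition}\label{prop:bdd}
Let $p\ge2$ and $\Lambda>0$. Suppose that
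$$\max_i|X_i|^2\le\Lambda\ \text{ a.s.},\qquad\sigma\le\Lambda,\qquad W_p\le\Lambda,\qquad\tau\le e^p\Lambda^2.$$
Then $\Lp Z\le C\Lambda$.
\end{proposition}

We assume these hypotheses for the rest of the section. Part I integrates out the signs, Part II bounds the contribution of small subsets of the sample, and Part III combines the two.

Let $k$ be the even integer with $p\le k<p+2$. For $S\subseteq\{1,\dots,N\}$, write
$$A_i=X_iX_i^T,\qquad M_S=\sum_{i\in S}A_i,\qquad\lambda(S)=\|M_S\|,\qquad\lambda_*=\max_{|S|\le k}\lambda(S),$$
and let $R_S$ be the matrix that Theorem~\ref{thm:loo} assigns to $(X_i)_{i\in S}$. Let $\mathcal D$ be the set of matrices $\rho\succeq0$ with $\tr\rho\le1$. For $t>0$, $z\ge0$ and $\rho,\rho'\in\mathcal D$, define
$$\phi_t(z)=z\min(t,kz),\qquad\Gamma_t(x;\rho,\rho')=|x|^2\,x^T\rho'x+\phi_t(x^T\rho x)+\phi_t(x^T\rho'x).$$

Fix a deterministic $\rho\in\mathcal D$ and let $z_i=X_i^T\rho X_i$. Diagonalizing $\rho$ shows that $\Lp{\tr(\rho Z)}\le W_p$. So Lemma~\ref{lem:K}, applied conditionally on the $X_i$, gives
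\begin{equation}\label{weak}
\big\|\,\|z\|_{(k)}\big\|_{L_p}\le C\Lambda,\qquad\sum_i\E\phi_t(X_i^T\rho X_i)\le Ct^2\quad\text{for }t\ge\Lambda .
\end{equation}
Consequently, for deterministic $\rho,\rho'\in\mathcal D$,
\begin{equation}\label{Gam}
\sum_i\E\,\Gamma_t(X_i;\rho,\rho')\le Ct^2\quad\text{for }t\ge\Lambda .
\end{equation}

Parts I and II both use the following pointwise estimate.

\begin{lemma}\label{lem:step}
Let $F(T)$, $|T|\le k$, be $n\times n$ matrices. Put $\rho_T=R_T/k$ and $\rho'_T=F(T)F(T)^T/\|F(T)\|_F^2$, with $\rho_T'=0$ if $F(T)=0$. If $|S|\le k$ and $\lambda(S)\le t$, then
$$\Big\|\sum_{i\in S}A_iF(S\setminus i)\Big\|_F^2\le4\sum_{i\in S}\|F(S\setminus i)\|_F^2\ \Gamma_t(X_i;\rho_{S\setminus i},\rho'_{S\setminus i}).$$
\end{lemma}
\begin{proof}
Let $w_i=X_i^TR_{S\setminus i}X_i$, and split a sum $\sum_{i\in S}c_iX_i$ according to whether $w_i\le t$. Bound the first part by Theorem~\ref{thm:loo}, with the other coefficients set to zero. The squared length of the second part is at most $\lambda(S)\sum_{w_i>t}c_i^2$. Therefore
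$$\Big|\sum_{i\in S}c_iX_i\Big|^2\le4\sum_{i\in S}c_i^2\big(|X_i|^2+\min(t,w_i)\big).$$
Apply this to each column of $\sum_iX_i\,X_i^TF(S\setminus i)$ and add the results. This replaces $c_i^2$ by
$$|F(S\setminus i)^TX_i|^2=\|F(S\setminus i)\|_F^2\,z_i',\qquad z_i'=X_i^T\rho'_{S\setminus i}X_i.$$
With $z_i=w_i/k=X_i^T\rho_{S\setminus i}X_i$, we have $\min(t,kz_i)z_i'\le\phi_t(z_i\vee z_i')\le\phi_t(z_i)+\phi_t(z_i')$. The lemma follows.
\end{proof}

\noindent{\bf Part I: The random signs.}
Define the random variables
$$\widehat\sigma^2=\Big\|\sum_i|X_i|^2A_i\Big\|,\qquad\widehat\tau=\sum_i|X_i|^4,\qquad V_t=\sup_{\rho\in\mathcal D}\sum_i\phi_t(X_i^T\rho X_i).$$

\begin{lemma}\label{lem:signs}
For fixed $X_1,\dots,X_N$ and any positive $t\ge\lambda_*$,
$$\E_\ve\|Z\|^k\le\widehat\tau\,(16\widehat\sigma^2+32V_t)^{(k-2)/2}.$$
\end{lemma}
\begin{proof}
Consider the Hilbert space of matrix families $F=(F(S))_{|S|\le k}$ with $\|F\|^2=\sum_S\|F(S)\|_F^2$. On it define
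$$(BF)(S)=\sum_{i\in S}A_iF(S\setminus i).$$
Sum the bound of Lemma~\ref{lem:step} over $S$, and reindex by $T=S\setminus i$:
$$\|BF\|^2\le4\sum_{|T|<k}\|F(T)\|_F^2\sum_{i\notin T}\Gamma_t(X_i;\rho_T,\rho'_T)\le4(\widehat\sigma^2+2V_t)\|F\|^2 .$$

Now let $f=\sum_{|S|<k}F(S)\prod_{i\in S}\ve_i$, so that $\E_\ve\|f\|_F^2=\|F\|^2$. Since $\ve_i^2=1$, the coefficient of $Zf$ at $S$ is
$$\sum_{i\in S}A_iF(S\setminus i)+\sum_{i\notin S}A_iF(S\cup i)=\big((B+B^*)F\big)(S).$$
Thus $\E_\ve\|Zf\|_F^2\le4\|B\|^2\,\E_\ve\|f\|_F^2$. Apply this to $f=Z,Z^2,\dots,Z^{k/2-1}$ in turn. Since $\E_\ve\|Z\|_F^2=\widehat\tau$ and $\|Z\|^k\le\|Z^{k/2}\|_F^2$, the lemma follows.
\end{proof}

\noindent{\bf Part II: Small subsets.}
\begin{lemma}\label{lem:small}
For $t\ge3200\Lambda$ we have $\PP(\lambda_*>t)\le C^p(\Lambda/t)^{p+2}$. Consequently $\Lp{\lambda_*}\le C\Lambda$.
\end{lemma}

A union bound over all $k$-subsets would be far too expensive. We count only those subsets that contribute jointly to a power of $M$, and show that at most $C^p$ of them matter on average.

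\begin{proof}
For $j\ge1$, let $\Psi_j(T)$ be the sum of the products $A_{i_j}\cdots A_{i_1}$ over all words with $\{i_1,\dots,i_j\}=T$. In particular $\Psi_j(\emptyset)=0$, and $\Psi_j(T)$ depends only on $(X_i)_{i\in T}$. Expanding the power and applying inclusion--exclusion gives
\begin{equation}\label{mob}
M_S^j=\sum_{T\subseteq S}\Psi_j(T),\qquad\Psi_j(T)=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}M_{T'}^j .
\end{equation}
Separating the last letter of each word gives
\begin{equation}\label{rec}
\Psi_{j+1}(T)=M_T\Psi_j(T)+\sum_{i\in T}A_i\Psi_j(T\setminus i).
\end{equation}
Call $T$ \emph{admissible} if $|T|\le k$ and $\lambda(T)\le2t$. This property depends only on $(X_i)_{i\in T}$, and it passes to subsets.

\medskip\noindent{\bf Step 1. Counting.}
Let $H_j=\E\sum_{T\text{ admissible}}\|\Psi_j(T)\|_F^2$, so that $H_1\le\tau$. By \eqref{rec} and Lemma~\ref{lem:step} with $F=\Psi_j$,
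$$H_{j+1}\le8t^2H_j+8\,\E\sum_{T\text{ admissible}}\|\Psi_j(T)\|_F^2\sum_{i\notin T}\Gamma_{2t}(X_i;\rho_T,\rho_T').$$
For each $T$, condition on $(X_i)_{i\in T}$. This fixes $\Psi_j(T)$, $\rho_T$, $\rho'_T$ and the admissibility of $T$, and it does not affect the remaining vectors. So \eqref{Gam} gives $H_{j+1}\le Ct^2H_j$. Hence
\begin{equation}\label{count}
H_k\le\tau\,(Ct^2)^{k-1}.
\end{equation}

\noindent{\bf Step 2. Splitting a bad set.}
Suppose $\lambda_*>t$. Choose an inclusion-minimal $S$ with $|S|\le k$ and $\lambda(S)>t$. Then $\lambda(S)\le t+\Lambda\le2t$, so all subsets of $S$ are admissible.

We use the following result \cite[Corollary 1.5]{MSS}. If $\sum_iu_iu_i^T=I$ and $|u_i|^2\le\eta$ for all $i$, then the indices can be split into two parts, each satisfying
$$\Big\|\sum u_iu_i^T\Big\|\le(1/\sqrt2+\sqrt\eta)^2.$$
Put $\theta=t/32$ and $u_i=(M_S+\theta I)^{-1/2}X_i$ for $i\in S$. Then $|u_i|^2\le\Lambda/\theta\le1/100$ and $\sum_{i\in S}u_iu_i^T\preceq I$. Add finitely many vectors of length at most $1/10$ to make the sum equal to $I$. Since $(1/\sqrt2+1/10)^2<2/3$, we obtain a partition $S=S_1\cup S_2$ with $M_{S_l}\preceq\frac23(M_S+\theta I)$ for $l=1,2$. Label the parts so that $\lambda(S_1)\ge t/2$. Rearranging the inequality for $l=1$ gives
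\begin{equation}\label{split}
M_{S_2}\succeq\tfrac12M_{S_1}-\theta I .
\end{equation}

By the first identity in \eqref{mob}, some $T\subseteq S_1$ satisfies $\|\Psi_k(T)\|\ge2^{-k}\lambda(S_1)^k\ge(t/4)^k$. By the second, $\|\Psi_k(T)\|\le2^k\lambda(T)^k$. Hence $\lambda(T)\ge t/8$.

For every set $T$, let $v_T$ be a unit top eigenvector of $M_T$, chosen as a Borel function of $(X_i)_{i\in T}$. For the set just found, $M_{S_1}\succeq M_T$ and \eqref{split} give
$$\sum_{i\in S_2}\ip{X_i,v_T}^2\ge\frac t{16}-\theta=\frac t{32}.$$
The set $S_2$ is disjoint from $T$ and has at most $k$ elements. We have shown that if $\lambda_*>t$, then for some $T$ both of the following events occur:
\begin{align*}
\mathcal E_T&=\big\{T\text{ is admissible and }\|\Psi_k(T)\|_F\ge(t/4)^k\big\},\\
\mathcal F_T&=\big\{\big\|(\ip{X_i,v_T}^21_{\{i\notin T\}})_i\big\|_{(k)}\ge t/32\big\}.
\end{align*}

\noindent{\bf Step 3. The union bound.}
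The event $\mathcal E_T$ and the vector $v_T$ are determined by $(X_i)_{i\in T}$. Given these vectors, $\mathcal F_T$ has probability at most $(C\Lambda/t)^p$. This follows from Markov's inequality and the first bound in \eqref{weak}, with $\rho=v_Tv_T^T$. By \eqref{count}, together with $k\le2p$ and $\tau\le e^p\Lambda^2$,
$$\sum_T\PP(\mathcal E_T)\le(4/t)^{2k}H_k\le C^p(\Lambda/t)^2 .$$
Multiplying the two estimates gives the tail bound. Integrating it against $pt^{p-1}\,dt$ gives $\E\lambda_*^p\le(C\Lambda)^p$.
\end{proof}

\noindent{\bf Part III: Proof of Proposition \ref{prop:bdd}.}
Let $m=\Lp Z$, which is finite because the vectors are bounded. Symmetrization and the contraction principle \cite[Lemma 6.3 and Theorem 4.4]{LT} give
$$\Lp{\widehat\sigma^2}\le\sigma^2+2\Big\|\sum_i\ve_i|X_i|^2A_i\Big\|_{L_p}\le\Lambda^2+2\Lambda m .$$
The function $\phi_\Lambda$ is $2\Lambda$-Lipschitz on $[0,\infty)$ and vanishes at $0$. Moreover $\sup_{\rho\in\mathcal D}|\tr(\rho Z)|=\|Z\|$. So \eqref{weak}, symmetrization, and the comparison theorem for contractions \cite[Theorem 4.12]{LT} give
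$$\Lp{V_\Lambda}\le C\Lambda^2+2\Big\|\sup_{\rho\in\mathcal D}\Big|\sum_i\ve_i\phi_\Lambda(X_i^T\rho X_i)\Big|\,\Big\|_{L_p}\le C\Lambda^2+8\Lambda m .$$

Set $\Theta^2=16\widehat\sigma^2+32V_{\Lambda+\lambda_*}$. We have $V_{\Lambda+\lambda_*}\le(1+\lambda_*/\Lambda)V_\Lambda$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:small},
$$\Lp\Theta^2=\|\Theta^2\|_{L_{p/2}}\le16\Lp{\widehat\sigma^2}+32\Lp{1+\lambda_*/\Lambda}\Lp{V_\Lambda}\le C(\Lambda^2+\Lambda m).$$

The summands of $\widehat\tau/\Lambda^2$ are independent and lie in $[0,1]$. Hence $\E\exp(\widehat\tau/\Lambda^2)\le\exp(2\tau/\Lambda^2)$, and therefore
$$\|\widehat\tau\|_{L_{p/2}}\le C(\tau+p\Lambda^2)\le Ce^p\Lambda^2.$$

Since $p\le k$, Lemma~\ref{lem:signs} gives $(\E_\ve\|Z\|^p)^{1/p}\le\widehat\tau^{1/k}\Theta^{1-2/k}$. By H\"older's inequality,
$$m\le\|\widehat\tau\|_{L_{p/2}}^{1/k}\Lp\Theta^{1-2/k}\le C\big(\Lambda+\Lp\Theta\big)\le C\big(\Lambda+\sqrt{\Lambda m}\big).$$
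It follows that $m\le C\Lambda$. This proves the proposition, and with it Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:rows}}\label{sec:rows}
We may assume $U_p>0$. Truncate at $L=eU_p$. Then
$$\sigma'^2\le L\|\E M\|\le L\nu,\qquad\tau'\le L\tr\E M\le e^pL\nu.$$
So Proposition~\ref{prop:bdd} applies to the $X_i'$ with $\Lambda=\sqrt{L\nu}+L+W_p$. Lemma~\ref{lem:trunc} and \eqref{sym} now give \eqref{rud}.

For \eqref{rows}, take $\nu=\|\E M\|$. Both $\nu$ and $W_p$ are at most $\sup_{|v|=1}\Lp{v^TMv}$, and $\sqrt{\nu U_p}\le\nu+U_p$. This gives the upper bound. The lower bound holds because $\|M\|\ge\max_i|X_i|^2$ and $\|M\|\ge v^TMv$ for every unit vector $v$.\qed

\section{Proof of Theorem \ref{thm:gauss}}\label{sec:gauss}
We first treat $Y=\sum_i\ve_ia_ib_i^T$. On the Hilbert space of vector families $(f(S))_{|S|\le k}$, define
$$(Bf)(S)=\sum_{i\in S}a_i\ip{b_i,f(S\setminus i)}.$$
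Define $\widetilde B$ in the same way with $a_i$ and $b_i$ exchanged. Theorem~\ref{thm:loo}, applied to the $a_i$, gives
$$\|Bf\|^2\le2\sum_{|T|<k}\sum_{i\notin T}\big(|a_i|^2+a_i^TR_Ta_i\big)\ip{b_i,f(T)}^2\le2(\sigma_G^2+k\sigma_*^2)\|f\|^2 .$$
For the last step, diagonalize $R_T$ and use $\tr R_T\le k$. The same bound holds for $\widetilde B$.

As in Lemma~\ref{lem:signs}, consider vector-valued polynomials in the signs of degree less than $k$. Multiplication by $Y$ acts on their coefficients as $B+\widetilde B^*$, and multiplication by $Y^T$ acts as $\widetilde B+B^*$. Each multiplication therefore increases the squared $L_2$ norm by a factor of at most $8(\sigma_G^2+k\sigma_*^2)$. Now
$$\tr(Y^TY)^{k/2}=\sum_{l\le n}|\cdots YY^TYe_l|^2,$$
with $k/2$ alternating factors in each term. Hence $\E\|Y\|^k\le n\big(8(\sigma_G^2+k\sigma_*^2)\big)^{k/2}$.

Finally, replace each pair $(a_i,b_i)$ by $J$ copies of $(a_i/\sqrt J,b_i)$. This changes neither $\sigma_G$ nor $\sigma_*$. As $J\to\infty$, the central limit theorem and Fatou's lemma give the bound for $G$. Taking $k$ of order $1+\log n$ and using $\sigma_*\le\sigma_G$ gives the last assertion.\qed

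\section{Proof of Theorem \ref{thm:loo}}\label{sec:loo}
Zero vectors contribute nothing, so we discard them. On positive definite $n\times n$ matrices consider
$$f_S(Q)=\log\det Q-\tr Q+\sum_{j\in S}\log(a_j^TQa_j).$$
This function is strictly concave. It tends to $-\infty$ at the boundary of the cone and at infinity, since the last sum is at most $|S|\log\tr Q$ plus a constant. So it has a unique maximizer $Q_S$, which depends continuously on the nonzero vectors $a_j$. We set $R_S=Q_S-I$.

\medskip\noindent{\bf The diagonal majorant.}
Write $Q=Q_S$ and $t_j=a_j^TQa_j$. The gradient of $f_S$ vanishes at $Q$, that is,
\begin{equation}\label{stat}
Q^{-1}+\sum_{j\in S}\frac{a_ja_j^T}{t_j}=I .
\end{equation}
Thus $Q^{-1}\preceq I$, which means $R_S\succeq0$. Multiplying \eqref{stat} by $Q$ and taking traces gives $\tr R_S=|S|$.

Equation \eqref{stat} also shows that $\sum_j\ip{a_j,x}^2/t_j\le1$ for every unit vector $x$. By the Cauchy--Schwarz inequality,
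\begin{equation}\label{maj}
\Big|\sum_{j\in S}c_ja_j\Big|^2\le\sum_{j\in S}c_j^2t_j .
\end{equation}

\noindent{\bf Removing one vector.}
Fix $i\in S$, and let $Q'=Q_{S\setminus i}$ and $t'_j=a_j^TQ'a_j$ for $j\in S$. Subtracting the equations \eqref{stat} for $S$ and for $S\setminus i$ gives
$$\frac{a_ia_i^T}{t_i}=Q'^{-1}-Q^{-1}+\sum_{j\ne i}\Big(\frac1{t_j'}-\frac1{t_j}\Big)a_ja_j^T .$$
Multiply by $Q-Q'$ and take traces. If $\mu_1\ge\dots\ge\mu_n>0$ are the eigenvalues of $Q'^{-1/2}QQ'^{-1/2}$, the result is
$$1-\frac{t_i'}{t_i}=\sum_{l=1}^n\Big(\mu_l+\frac1{\mu_l}-2\Big)+\sum_{j\ne i}\frac{(t_j-t_j')^2}{t_jt_j'}.$$
Every term on the right is nonnegative.

Let $\mu=t_i/t_i'$, so that $\mu\le\mu_1$. If $\mu>1$, then since $x+1/x$ increases on $[1,\infty)$,
$$1-\frac1\mu\ge\mu+\frac1\mu-2.$$
This says $(\mu-1)(\mu-2)\le0$. So $\mu\le2$ in all cases, and
$$t_i\le2t_i'=2\big(|a_i|^2+a_i^TR_{S\setminus i}\,a_i\big).$$
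Substituting this into \eqref{maj} completes the proof.\qed

\appendix
\section{Proof of Lemma \ref{lem:K}}
Let $z_1^*\ge z_2^*\ge\cdots$ be the ordered coordinates of $z$. By the Cauchy--Schwarz inequality,
$$\|z\|_{(k)}\le\sum_{i\le p}z_i^*+\sqrt{2p}\,\Big(\sum_{i>p}z_i^{*2}\Big)^{1/2}.$$
By Hitczenko's theorem \cite{Hit}, the right side is comparable to $\Lp{\sum_i\ve_iz_i}$. This proves the first claim.

For the second, put $t'=t+\|z\|_{(k)}$ and $h_i=\min(1,kz_i/t')$. Then $h_iz_i\ge t'h_i^2/k$. Suppose $\sum_ih_i^2=\alpha^2k$ with $\alpha>1$. Testing the definition of $\|z\|_{(k)}$ with $h/\alpha$ gives $\|z\|_{(k)}\ge\alpha t'$, which is impossible. So $\sum_ih_i^2\le k$, and
$$\sum_iz_i\min(t,kz_i)\le t'\sum_ih_iz_i\le t'\|z\|_{(k)}.$$

\section{Proof of Lemma \ref{lem:trunc}}
Let $\zeta_i=|X_i|^21_{\{|X_i|^2>L\}}$, and let $J$ be the number of nonzero $\zeta_i$. By Markov's inequality, $\PP(J\ge1)\le e^{-q}\le1/2$. Independence then gives
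$$U_q^q\ge\sum_i\E\,\zeta_i^q\,1_{\{\zeta_j=0\text{ for all }j\ne i\}}\ge\frac12\sum_i\E\zeta_i^q .$$
In particular $\E J\le2U_q^q/L^q\le2e^{-q}$, so $\E e^{qJ}\le\exp(e^q\E J)\le e^2$. Since $\|Z-Z'\|\le\sum_i\zeta_i$, using independence once more we obtain
$$\E\|Z-Z'\|^q\le\E\,J^{q-1}\sum_i\zeta_i^q\le\E(1+J)^{q-1}\sum_i\E\zeta_i^q\le2e^2U_q^q .$$

\begin{thebibliography}{99}\small
\bibitem{Abd} P. Abdalla. Covariance estimation under missing observations and $L_4$--$L_2$ moment equivalence. \emph{Electron. J. Stat.} 18, 2024.
\bibitem{AZ} P. Abdalla and N. Zhivotovskiy. Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. arXiv:2205.08494.
\bibitem{ALPT} R. Adamczak, A. Litvak, A. Pajor and N. Tomczak-Jaegermann. Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles. \emph{J. Amer. Math. Soc.} 23, 2010.
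\bibitem{AGOS} N. Anari, L. Gurvits, S. Oveis Gharan and A. Saberi. Simply exponential approximation of the permanent of positive semidefinite matrices. \emph{FOCS}, 2017.
\bibitem{BBH} A. Bandeira, M. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.
\bibitem{BH} A. Bandeira and R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44, 2016.
\bibitem{BK} R. Blume-Kohout. Hedged maximum likelihood quantum state estimation. \emph{Phys. Rev. Lett.} 105, 2010.
\bibitem{Bou} J. Bourgain. Random points in isotropic convex sets. In \emph{Convex Geometric Analysis}, MSRI Publ. 34, 1999.
\bibitem{BrH} T. Brailovskaya and R. van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34, 2024.
\bibitem{GLPT} O. Gu\'edon, A. Litvak, A. Pajor and N. Tomczak-Jaegermann. On the interval of fluctuation of the singular values of random matrices. \emph{J. Eur. Math. Soc.} 19, 2017.
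\bibitem{HWZ} Y. He, K. Wang and Y. Zhu. Sparse Hanson--Wright inequalities with applications. arXiv:2410.15652.
\bibitem{Hit} P. Hitczenko. Domination inequality for martingale transforms of a Rademacher sequence. \emph{Israel J. Math.} 84, 1993.
\bibitem{JMSW} M. Jirak, S. Minsker, Y. Shen and M. Wahl. Concentration and moment inequalities for sums of independent heavy-tailed random matrices. arXiv:2407.12948.
\bibitem{KL} V. Koltchinskii and K. Lounici. Concentration inequalities and moment bounds for sample covariance operators. \emph{Bernoulli} 23, 2017.
\bibitem{Lat} R. Lata{\l}a. Estimation of moments of sums of independent real random variables. \emph{Ann. Probab.} 25, 1997.
\bibitem{LHY} R. Lata{\l}a, R. van Handel and P. Youssef. The dimension-free structure of nonhomogeneous random matrices. \emph{Invent. Math.} 214, 2018.
\bibitem{LS} R. Lata{\l}a and W. \'Swi\k{a}tkowski. Norms of randomized circulant matrices. \emph{Electron. J. Probab.} 27, 2022.
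\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{Lou} K. Lounici. High-dimensional covariance matrix estimation with missing observations. \emph{Bernoulli} 20, 2014.
\bibitem{MSS} A. Marcus, D. Spielman and N. Srivastava. Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math.} 182, 2015.
\bibitem{MP} S. Mendelson and G. Paouris. On the singular values of random matrices. \emph{J. Eur. Math. Soc.} 16, 2014.
\bibitem{NN} J. Nelson and H. Nguyen. OSNAP: faster numerical linear algebra algorithms via sparser subspace embeddings. \emph{FOCS}, 2013.
\bibitem{Rud} M. Rudelson. Random vectors in the isotropic position. \emph{J. Funct. Anal.} 164, 1999.
\bibitem{Seg} Y. Seginer. The expected norm of random matrices. \emph{Combin. Probab. Comput.} 9, 2000.
\bibitem{SV} N. Srivastava and R. Vershynin. Covariance estimation for distributions with $2+\varepsilon$ moments. \emph{Ann. Probab.} 41, 2013.
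\bibitem{Tik} K. Tikhomirov. Sample covariance matrices of heavy-tailed distributions. \emph{Int. Math. Res. Not.}, 2018.
\bibitem{Tik2} K. Tikhomirov. Level-set entropy and sparse randomized embeddings. arXiv:2607.23017.
\bibitem{Tro} J. Tropp. The expected norm of a sum of independent random matrices: an elementary approach. In \emph{High Dimensional Probability VII}, 2016.
\bibitem{Ver} R. Vershynin. How close is the sample covariance matrix to the actual covariance matrix? \emph{J. Theoret. Probab.} 25, 2012.
\bibitem{Zhou} S. Zhou. Sparse Hanson--Wright inequalities for subgaussian quadratic forms. \emph{Bernoulli} 25, 2019. Theorem numbers refer to the arXiv version.
\end{thebibliography}
\end{document}
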